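\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newenvironment{remark}{\vskip6pt\noindent{\it Remark.}}{\vskip6pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpbar}{\overline{\C P^2}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}

\title{Generalized complex structures on blow-ups of\\ almost complex 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

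\maketitle

\begin{abstract}
We prove that every closed almost complex 4-manifold with $b^+>0$,
and in particular every simply connected one, admits a generalized
complex structure after finitely many blow-ups. The structure can be
chosen integrable with respect to any closed 3-form. It is symplectic
away from a connected surface, along which it changes type to second
order. It follows that every closed oriented 4-manifold is a
connected summand of a generalized complex manifold.
\end{abstract}

\section*{Introduction}

A manifold carrying a generalized complex structure \cite{Hi,Gu} is
almost complex, and the basic existence problem of the subject is to
decide how far the converse holds. In dimension four, complex and
symplectic structures are both severely restricted, by the
classification of surfaces and by Seiberg--Witten theory. Many of
these restrictions survive blowing up: no blow-up of $3\C P^2$, for
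instance, is complex or symplectic.

Cavalcanti and Gualtieri showed that generalized complex structures
are more plentiful \cite{CG07}, and proved in \cite{CG09} that
$n\C P^2\#m\cpbar$ has one whenever it is almost complex. Further
families were found by Torres \cite{To}, Goto and Hayano \cite{GH},
and Cavalcanti, Klaasse and Witte \cite{CKW}. These are built by
surgeries and sums from particular manifolds which already carry
geometric structures. They are all \emph{stable}, meaning that the
type change locus is cut out transversally, and hence is a union of
tori. In the opposite direction, Cavalcanti and Wensink \cite{CW}
have recently found almost complex 4-manifolds which have neither a
stable structure nor one of constant type.

In this article we prove an existence theorem whose hypotheses
involve only Betti numbers (Theorem~\ref{thm:main}):

\begin{quote}\it
Let $M$ be a closed connected oriented 4-manifold with $b^+>0$ and
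$b^+-b_1$ odd. Then for all sufficiently large $k$, the manifold
$M\#k\cpbar$ admits a generalized complex structure, integrable with
respect to any prescribed closed 3-form.
\end{quote}

\noindent
The parity condition holds for every almost complex 4-manifold and is
unchanged by blowing up, so it is necessary. Thus, up to blow-ups,
the criterion of \cite{CG09} is valid for every 4-manifold with
$b^+>0$, whatever its fundamental group or smooth structure. The
statement is analogous to the theorem of Taubes \cite{Ta92} that
every closed oriented 4-manifold has an anti-self-dual metric after
sufficiently many blow-ups.

The proof leaves the class of stable structures. We first construct,
on a blow-up of $M$, a closed 2-form which is symplectic away from a
single torus $T$. If $T$ were homologically essential, a small
perturbation of this form would be symplectic everywhere. Our torus
bounds a solid torus, but we find a closed symplectic surface
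$\Sigma$ passing through the core of this solid torus, in such a way
that $T$ is essential in the complement of $\Sigma$. The perturbation
then exists, at the cost of a residue along $\Sigma$. The surface
$\Sigma$ has large genus, so it cannot be a stable type change locus.
After further blow-ups, however, it can be a type change locus of
order two, and a double pole is able to absorb the residue.

Several of the ingredients have precedents. The decomposition of $M$
is adapted from the construction of near-symplectic forms by Gay and
Kirby \cite{GK}. The perturbation near $T$ is the mechanism behind
Giroux's weak fillings of the tight 3-tori \cite{Gi} (see also
\cite{NW}), and is close to Gompf's perturbation of Lagrangian tori
\cite{Go}. The surface $\Sigma$ is closed up by a symplectic hat in
the sense of Etnyre and Golla \cite{EG}. Type change of order two
along the zero section of $T\Sigma$ already occurs as an example in
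\cite[Section 1]{CG09}.

The plan of the paper is the following. In Section~\ref{sec:gcs} we
recall the description of generalized complex structures by
differential forms and give the model for a double pole with residue.
In Section~\ref{sec:surgery} we introduce the local model near $T$
and the surgery which produces generalized complex structures.
Sections~\ref{sec:handles} and \ref{sec:surfaces} construct the
2-form and the surface which the surgery requires. In
Section~\ref{sec:examples} we deduce the main theorem and give
examples. A lemma on surface braids is proved in the Appendix.


\section{Generalized complex structures}\label{sec:gcs}

All 4-manifolds are smooth, connected and oriented, and all
symplectic, almost complex and generalized complex structures are
required to induce the given orientation. A \emph{blow-up} of $M$ is
a smooth manifold $M\#k\cpbar$.

Let $H$ be a closed 3-form on a 4-manifold $M$. A generalized complex
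structure on $(M,H)$ is determined by its canonical line bundle
$K\subset\wedge^\bullet T^*_\C M$. We only consider structures for
which $K$ consists of even forms. By \cite{Gu}, a line bundle of even
forms arises in this way exactly when its local generators
$\rho=\rho_0+\rho_2+\rho_4$ are
\begin{enumerate}
\item pure: $\rho_2\wedge\rho_2=2\rho_0\rho_4$;
\item nondegenerate:
$\rho_2\wedge\bar\rho_2-\rho_0\bar\rho_4-\bar\rho_0\rho_4>0$;
\item integrable: $d\rho+H\wedge\rho=i_X\rho+\xi\wedge\rho$ for some
vector field $X$ and 1-form $\xi$.
\end{enumerate}
Given the first two conditions, the third is the vanishing of a
tensor, so it may be checked on a dense set. Where $\rho_0\neq0$, the
bundle $K$ is generated by $e^{B+i\omega}$ for real 2-forms $B$ and
$\omega$, and the conditions say that $\omega$ is symplectic and
$dB=-H$. The zero set of $\rho_0$ is the \emph{complex locus}.
Multiplying $K$ by $e^{B'}$, for a real 2-form $B'$, replaces $H$ by
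$H-dB'$. Hence existence depends only on the class
$[H]\in H^3(M,\R)$.

\begin{definition}
A generalized complex structure has \emph{type change of order two}
along a smooth surface $\Sigma$ if its complex locus is $\Sigma$ and,
near each point of $\Sigma$, there is a generator with $\rho_0=w^2$
for a complex-valued function $w$ vanishing transversally.
\end{definition}

Our model for this behaviour lives on a ruled surface.

\begin{ex}\label{ex:cotangent}
Let $\Sigma$ be a closed Riemann surface with a positive area form
$\sigma$. We regard $T^*\Sigma$ as a holomorphic line bundle, and
omit pullbacks from $\Sigma$ in the notation. The tautological 1-form
is $\tau=p\,dz$ in local coordinates, and we set
\[
\omega_\sigma=\Im d\tau+\sigma .
\]
Since $d\tau\wedge\sigma=0$, we have
$\omega_\sigma^2=(\Im d\tau)^2>0$. So $\omega_\sigma$ is symplectic,
and the zero section is a symplectic surface with area form $\sigma$
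and self-intersection $2g(\Sigma)-2$. This is the usual twisted
cotangent bundle; compare \cite{Mc}.

Fix a conformal metric on $\Sigma$. At each point of $T^*\Sigma$, the
forms $\Re\tau$ and $\Im\tau$ are orthogonal covectors on $\Sigma$ of
the same length $r$, where locally $r^2=h(z)|p|^2$. Away from the
zero section, define the real 1-form $\vartheta$ by
\[
\Theta=\frac{dp}{p}+\del\log h=d\log r+i\vartheta .
\]
Then $\vartheta$ is a connection form, $d\vartheta$ is pulled back
from $\Sigma$, and $d\tau=\Theta\wedge\tau$. We compactify
$T^*\Sigma$ to a ruled surface by adding a section $\Sigma_\infty$ at
$r=\infty$.
\end{ex}

Let $a$ and $b$ be closed real 1-forms on $\Sigma$, and let $\psi(r)$
be a smooth function with values in $[0,1]$ which equals $1$ for
large $r$. Away from the zero section, consider the 2-form
\[
\Omega=\Theta\wedge(\tau+a+i\psi b)+i\sigma,
\]
whose imaginary and real parts are
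\begin{equation}\label{eq:ReIm}
\begin{aligned}
\Im\Omega&=\omega_\sigma+\vartheta\wedge a+\psi\,d\log r\wedge b,\\
\Re\Omega&=d\big(\Re\tau+(\log r)\,a\big)-\psi\,\vartheta\wedge b.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:pole}
The form $\Im\Omega$ is closed, and it is symplectic wherever
$|a|+\psi|b|<r$. Near $\Sigma_\infty$, the line bundle generated by
$e^\Omega$ extends to a generalized complex structure, with $H=0$,
which has type change of order two along $\Sigma_\infty$.
\end{proposition}

\begin{proof}
We use repeatedly that a product of three covectors pulled back from
$\Sigma$ vanishes. In particular
$d\vartheta\wedge a=d\vartheta\wedge b=0$. Hence $\Im\Omega$ is
closed, and so is $\Re\Omega$ where $\psi\equiv1$. Also
$\Omega\wedge\Omega=0$, and
\[
(\Im\Omega)^2=2\,d\log r\wedge\vartheta\wedge(\Re\tau+a)\wedge
(\Im\tau+\psi b).
\]
If $|a|+\psi|b|<r$, the last two factors form a positive basis of
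covectors on $\Sigma$. This proves the first claim.

Near $\Sigma_\infty$ we have coordinates $(w,z)$ with $w=1/p$, and
\[
w^2e^\Omega=w^2-dw\wedge dz+(w^2\del\log h-w\,dw)\wedge(a+ib)
+iw^2\sigma .
\]
This form is smooth and pure. It equals $-dw\wedge dz$ along $w=0$,
so it is nondegenerate near $\Sigma_\infty$. The lines it spans in
different charts agree by continuity, and integrability holds because
$d\Omega=0$ for small $w\neq0$.
\end{proof}


\section{Surgery along a surface}\label{sec:surgery}

The input for our surgery is a closed 2-form which vanishes along a
torus, in the manner of the following example.

\begin{ex}\label{ex:model}
On $S^1\times\R\times\R^2$, let $\theta_1$ and $x$ be the coordinates
on the first two factors. On the last factor, let $\theta_2$ be the
polar angle and let $y\geq0$ be half the square of the radius. We
orient this manifold by
$\nu=dx\wedge d\theta_1\wedge dy\wedge d\theta_2$. Put
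\[
\zeta=x+iy,\qquad \mu=\zeta^3+3\zeta,\qquad
\lambda=\Re\mu\,d\theta_1+\Im\mu\,d\theta_2 .
\]
The form $\lambda$ is smooth, because $\Im\mu=y(3x^2-y^2+3)$ is
divisible by $y$. We will use the three submanifolds
\[
U=\{|\zeta|\leq2\}\cong S^1\times B^3,\qquad
A=U\cap\{y=0\},\qquad T=\{\zeta=i\}.
\]
We have $(d\lambda)^2=2|\mu'|^2\nu$, where $\mu'=3(\zeta^2+1)$. So
$d\lambda$ is symplectic away from the torus $T$. It restricts to
$3(x^2+1)\,dx\wedge d\theta_1$ on $A$, which is therefore a
symplectic annulus.

The Liouville field of $\lambda$ preserves $\theta_1,\theta_2$ and
moves $\zeta$ with velocity $\mu/\mu'$. It is tangent to $A$. It
points out of $U$ along $\del U$, since
\[
\frac{\mu}{\zeta\mu'}=\frac13\Big(1+\frac{2}{\zeta^2+1}\Big)
\]
has positive real part for $|\zeta|=2$. Thus $\lambda$ defines a
contact structure on $\del U$, for which $\del A$ is a positively
transverse link with two components. On $\del U$ the function
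$\Im\mu$ vanishes at $x=\frac12$, so the disc
$\del U\cap\{\theta_1=0,\ x\geq\frac12\}$ is tangent to the contact
planes along its boundary. Hence $\del U$ is \emph{overtwisted}.

Finally, on $\{y>0\}$ consider the closed form
\[
\kappa=dx\wedge dy-d\theta_1\wedge d\theta_2,
\]
which has nonzero integral over $T$. It satisfies
$d\lambda\wedge\kappa=0$ and $\kappa^2=2\nu$. So for any real
function $f$,
\begin{equation}\label{eq:square}
(d\lambda+f\kappa)^2=2\big(|\mu'|^2+f^2\big)\nu .
\end{equation}
\end{ex}

\begin{definition}
A closed 2-form $\omega$ on a 4-manifold is a symplectic form
\emph{branched along a torus $T$} if it is symplectic away from $T$
and is isomorphic near $T$ to the form $d\lambda$ of
Example~\ref{ex:model}.
\end{definition}

\begin{lem}\label{lem:perturb}
Let $\omega$ be a symplectic form branched along $T$, and let $\eta$
be a closed 2-form equal to $\kappa$ near $T$. On any given compact
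set, $\omega+\eps\eta$ is symplectic for all sufficiently small
$\eps\neq0$.
\end{lem}

\begin{proof}
On a fixed neighbourhood of $T$ this holds for every $\eps\neq0$, by
\eqref{eq:square}. On the rest of the compact set $\omega$ is
nondegenerate, which is an open condition.
\end{proof}

Such a form $\eta$ exists only if $T$ is homologically essential. To
obtain a generalized complex structure, it is enough for $T$ to be
essential in the complement of a suitable surface.

\begin{theorem}\label{thm:surgery}
Let $M$ be a closed 4-manifold with a symplectic form $\omega$
branched along $T$. Let $\Sigma\subset M\setminus T$ be a closed
connected symplectic surface of genus $g\geq2$ such that
\[
\Sigma\cdot\Sigma=2-2g\qquad\text{and}\qquad
[T]\neq0\in H_2(M\setminus\Sigma,\R).
\]
Then $M$ admits a generalized complex structure, with $H=0$, which
has type change of order two along $\Sigma$. If
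$H_1(\Sigma,\R)\to H_1(M,\R)$ is surjective, the same holds for every
closed 3-form $H$.
\end{theorem}

\begin{proof}
We first give $M\setminus\Sigma$ the end of a cotangent bundle, using
a symplectic sum \cite{Go}. Let $\sigma=\omega|_\Sigma$, choose a
compatible complex structure on $\Sigma$, and let $P\to\Sigma$ be the
unit normal bundle, with a connection form $\gamma$. By the
symplectic neighbourhood theorem, a punctured neighbourhood of
$\Sigma$ in $M$ is isomorphic to $(0,u_0)\times P$ with the form
$\sigma+d(u\gamma)$, where $u$ is half the square of the radius. The
zero section of $(T^*\Sigma,\omega_\sigma)$ has the same area form
and the opposite normal bundle. So, for small $u_0$, it has a
punctured neighbourhood isomorphic to $(-u_0,0)\times P$, with the
form given by the same expression. We obtain a manifold
\[
W=(M\setminus\Sigma)\ \cup\ \big((-u_0,u_0)\times P\big)\ \cup\
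(T^*\Sigma\setminus0)
\]
with a symplectic form branched along $T$, which we still call
$\omega$.

The closed manifold $W\cup\Sigma_\infty$ is obtained from $M$ by
removing a tubular neighbourhood of $\Sigma$ and gluing in a disc
bundle over $\Sigma_\infty$, by an isomorphism of the boundary circle
bundles. We may therefore identify $(W\cup\Sigma_\infty,
\Sigma_\infty)$ with $(M,\Sigma)$, by a diffeomorphism which is the
identity outside a small neighbourhood of $\Sigma$.

Since $[T]\neq0$ in $H_2(W,\R)$, there is a closed 2-form $\eta$ on
$W$ with $\int_T\eta=\int_T\kappa$. The end
$E=\{r\geq1\}\subset T^*\Sigma$ retracts onto a circle bundle with
nonzero Euler number. By the Gysin sequence, every class in
$H^2(E,\R)$ is represented by $\vartheta\wedge a$ for a closed 1-form
$a$ on $\Sigma$. After subtracting an exact form, we may thus assume
that
\[
\eta=\kappa\ \text{ near }T,\qquad
\eta=\vartheta\wedge a\ \text{ on }E.
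\]
The closure of $W\setminus E$ is compact. By Lemma~\ref{lem:perturb},
we can fix $\eps>0$ so that $\omega+\eps\eta$ is symplectic there and
$\eps|a|<\frac12$.

Let $b$ be any closed 1-form on $\Sigma$. Choose $\psi(r)$ as in
Section~\ref{sec:gcs}, vanishing for $r\leq2+2\max|b|$, and extend it
by zero from $E$ to $W$. Define
\begin{align*}
\omega'&=\omega+\eps\eta+\psi\,d\log r\wedge b,\\
B&=d\big(\psi\cdot(\Re\tau+\eps(\log r)\,a)\big)
-\psi\,\vartheta\wedge b .
\end{align*}
Compare these with \eqref{eq:ReIm}, with $\eps a$ in place of $a$. On
$E$ we have $\omega'=\Im\Omega$ and $\eps|a|+\psi|b|<r$, so $\omega'$
is symplectic on all of $W$. Near $\Sigma_\infty$ we have
$B+i\omega'=\Omega$. By Proposition~\ref{prop:pole}, the form
$e^{B+i\omega'}$ defines a generalized complex structure on $M$ with
type change of order two along $\Sigma$. It is integrable with
respect to
\[
H=-dB=d(\psi\vartheta)\wedge b,
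\]
which vanishes near $\Sigma$. Taking $b=0$ gives the first assertion.

The form $d(\psi\vartheta)$ extends over $\Sigma$ as $\pm2\pi$ times
a Thom form. So, up to this factor, $[b]\mapsto[H]$ is the Gysin map
$H^1(\Sigma,\R)\to H^3(M,\R)$. This map is Poincar\'e dual to
$H_1(\Sigma,\R)\to H_1(M,\R)$, and the second assertion follows.
\end{proof}


\section{Handle decompositions}\label{sec:handles}

In this section we express a blow-up of $M$ as the union of the model
$U$, a Weinstein cobordism, and a disc bundle of positive degree,
following the strategy of Gay and Kirby \cite{GK}. Contact structures
are positive and co-oriented, and cobordisms run from their concave
to their convex boundary. We use the following known results.

\begin{itemize}
\item[(a)] Two overtwisted contact structures on a closed 3-manifold
which are homotopic as plane fields are isotopic \cite{El}.

\item[(b)] Let $X$ be a 4-dimensional cobordism built on a closed
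connected overtwisted contact manifold from handles of index $1$ and
$2$. Let $J$ be an almost complex structure on $X$, compatible with
the symplectization near the lower boundary. Then $X$ has a Weinstein
structure with the given handles and the given lower contact
boundary, whose compatible almost complex structures are homotopic to
$J$, and whose upper boundary is overtwisted. See
\cite[Theorem 13.1]{CE}, and also \cite[Section 2]{EM}. The last
property holds because all attaching spheres can be kept away from
one overtwisted disc.

\item[(c)] If $Y_-$ is the result of contact $(+1)$-surgery on a
Legendrian link in $Y$, then the trace of the surgery, turned upside
down, is a Weinstein cobordism from $Y_-$ to $Y$. This is the
cancellation lemma of Ding and Geiges \cite{DG}.
\end{itemize}

\begin{ex}\label{ex:bundle}
Let $F$ be a closed Riemann surface and let $p_1,\dots,p_d$ be
distinct points of $F$, with $d\geq1$. The line bundle
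$\Lambda=\mathcal O(p_1+\dots+p_d)$ has a holomorphic section $s$
with simple zeros at these points. Choose a Hermitian metric of
positive curvature on $\Lambda$, and let $N$ and $Y$ be the unit disc
and circle bundles. For $v\in\Lambda\setminus F$, put
\[
q=-\log|v|^2,\qquad \alpha=d^cq,\qquad\text{where }
d^c=\tfrac i2(\bar\del-\del).
\]
Then $N\setminus F=[0,\infty)\times Y$, the form $\alpha$ is pulled
back from $Y$, and $d\alpha$ is the pullback of a positive area form
on $F$. So $\alpha$ is a contact form on $Y$. Its Reeb flow rotates
the fibres clockwise.

Given $c>0$, choose a function $f(q)$ with $f>0$ and $f'>0$, equal to
$ce^q$ near $q=0$ and to $c'-e^{-q}$ for large $q$, where $c'$ is a
constant. The form
\[
\omega_N=d(f\alpha)=f'\,dq\wedge\alpha+f\,d\alpha
\]
equals $c'd\alpha+dd^c|v|^2$ near $F$, and hence is a K\"ahler form
on all of $N$. Thus $N$ can be glued to any convex boundary with
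contact form $c\alpha$.

The fibres of $Y$ over the points $p_i$ are the binding of an open
book, whose fibration is $\arg(s/v)$. Each page projects
diffeomorphically to $F\setminus\{p_i\}$, so $d\alpha$ is an area
form on it. Its oriented boundary runs clockwise around the fibres,
so $\alpha$ is positive on the binding. Hence this open book supports
$\ker\alpha$.
\end{ex}

\begin{lem}\label{lem:cap}
Let $C$ be obtained by attaching $l\geq1$ one-handles to the disc
bundle of Euler number $d\geq1$ over a closed connected oriented
surface $F_0$. Then $C\cong X_+\cup_YN$. Here $N$ is as in
Example~\ref{ex:bundle}, with $g(F)=g(F_0)+l$ and $[F]=[F_0]$, and
$X_+$ is a Weinstein cobordism, consisting of 2-handles, from an
overtwisted contact manifold $Y_-$ to $Y$.
\end{lem}

\begin{proof}
Let $F$ have genus $g(F_0)+l$, and choose $l$ disjoint, homologically
independent simple closed curves on it. Adding a closed 1-form on $F$
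to $\alpha$ changes $\ker\alpha$ only by an isotopy, by Gray's
theorem. So we may suppose that the connection $\ker\alpha$ has
trivial holonomy along these curves. Their horizontal lifts $K_i$ are
then Legendrian knots in $Y$.

Over an annulus around the $i$-th curve, trivialize $N$ as
$S^1\times I\times D^2$, so that $K_i=S^1\times\{\mathrm{pt}\}$. The
contact framing of $K_i$ is given by the fibre direction, and so it
is the product framing. Attaching a 2-handle along $K_i$ with this
framing turns $S^1\times I\times D^2$ into two copies of
$D^2\times D^2$ joined by a 1-handle. Doing this for all $i$ turns
$N$ into a disc bundle over the compressed surface, with $l$
one-handles attached. The compressed surface has genus $g(F_0)$ and
is homologous to $F$, so the resulting manifold is $C$.

Let $K_i'$ be a Legendrian stabilization of $K_i$, inside a standard
neighbourhood of $K_i$. The framing used above is one more than the
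contact framing of $K_i'$. Hence $X_+=C\setminus\operatorname{int}N$
is the trace of contact $(+1)$-surgery on the $K_i'$, and (c)
applies. A Legendrian push-off of $K_1$ lying outside the standard
neighbourhood bounds a meridian disc of the surgered solid torus, and
the disc framing agrees with the contact framing. So $Y_-$ is
overtwisted.
\end{proof}

\begin{proposition}\label{prop:decomposition}
Let $M$ be a closed 4-manifold with $b^+>0$ and $b^+-b_1$ odd. Then
$M$ has a blow-up of the form
\[
M_1=U\cup X\cup N,
\]
where $U$ and $N$ are as in Examples~\ref{ex:model} and
\ref{ex:bundle}, with $g(F)\geq1$, and $X$ is a Weinstein cobordism
from $\del U$ to $Y$. The critical points of $X$ have index $1$ or
$2$, those of index $1$ come first, and no Liouville trajectory joins
two critical points of the same index.
\end{proposition}

\begin{proof}
Choose a connected oriented surface $F_0\subset M$ with
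$d=F_0\cdot F_0>0$. Build $M$ from a tubular neighbourhood of $F_0$
using no 0-handles, some number $l_0$ of 1-handles, some 2-handles,
at least one 3-handle, and a single 4-handle.

Write $e$ for the Euler characteristic. By hypothesis,
\begin{equation}\label{eq:parity}
2e(M)+2\sign(M)=4(1-b_1+b^+)
\end{equation}
is divisible by $8$. Let $c$ be an integral lift of $w_2(M)$. Then
$c^2\equiv\sign(M)$ mod $8$ and $c\cdot F_0\equiv d$ mod $2$, so
there are integers $k$ and $l$ with
\begin{equation}\label{eq:kl}
c^2=2e(M)+3\sign(M)+8k,\qquad c\cdot F_0=2-2\big(g(F_0)+l\big)+d .
\end{equation}
Subtracting from $c$ a large even multiple of the Poincar\'e dual of
$F_0$, we arrange that $k\geq0$ and $l>l_0$. We then add cancelling
pairs of 1- and 2-handles until there are exactly $l$ one-handles.

Let $M_1=M\#k\cpbar$. It has $k$ further 2-handles, with exceptional
classes $E_i$. The class $c+3\sum E_i$ lifts $w_2(M_1)$, and its
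square is
\[
c^2-9k=2e(M_1)+3\sign(M_1).
\]
By Wu's theorem \cite[Section 1.4]{GS}, it is the first Chern class
of an almost complex structure $J$ on $M_1$.

Let $C$ be the union of the neighbourhood of $F_0$ with the
1-handles, and write $C=X_+\cup N$ as in Lemma~\ref{lem:cap}.
Identify the union of the 4-handle and one 3-handle with $U$. What
remains, read upside down, is a cobordism $X_-$ from $\del U$ to
$Y_-$ with handles of index $1$ and $2$.

Both $C$ and $U$ have almost complex structures of their own. On $C$
we take one compatible with the symplectic form of $X_+\cup N$ and
preserving the contact planes of $Y_-$. Since $F$ is symplectic, its
first Chern class takes the value $2-2g(F)+d$ on $F$. By
\eqref{eq:kl}, so does $c_1(J)$. On $U$ we take one compatible with
$d\lambda+f\kappa$, where $f$ is a bump function supported near $T$
and nonzero on $T$; this form is nondegenerate by \eqref{eq:square}.

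Almost complex structures are sections of an $S^2$-bundle. On a
manifold with the homotopy type of a 2-complex, the only obstruction
to a homotopy between two of them is a class in $H^2$, whose double
is the difference of their first Chern classes. Now $H^2(U,\Z)=0$,
and $H^2(C,\Z)=\Z$ is detected by evaluation on $F$. So we may
homotope $J$ to agree with the chosen structures on $U$ and $C$.

Apply (b) to $X_-$ and $J$, with the 1-handles on one level and the
2-handles on a higher one. The resulting contact structure on $Y_-$
is overtwisted and is homotopic to the field of $J$-complex
tangencies. By (a), it is isotopic to the contact structure induced
by $X_+$. After rescaling $X_+$ and inserting a piece of
symplectization, we may glue $X_-$ to $X_+$ by a contactomorphism
isotopic to the identity. This gives $X$. For a generic such
contactomorphism, the attaching circles of $X_+$ miss the belt
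circles of the 2-handles of $X_-$, which gives the last assertion.
\end{proof}

The manifold $M_1$ therefore carries a symplectic form branched along
the torus $T\subset U$. Note also that $M_1$ is obtained from $N$ by
attaching handles of index at least $2$, so that
$H_1(F,\Z)\to H_1(M_1,\Z)$ is surjective.


\section{Symplectic surfaces}\label{sec:surfaces}

We now extend the annulus $A\subset U$ to a closed symplectic
surface, first across $X$ and then across a blow-up of $N$. All
transverse links are positively transverse.

Let $V=U\cup X$. By \emph{stretching} $V$ we mean cutting it along a
regular level of $X$, inserting a piece of the symplectization of
that level, and rescaling the Liouville form above it. This changes
neither $U$, nor the diffeomorphism type of $V$, nor the contact
structure on its boundary $Y$.

There are two ways to extend a symplectic surface which ends in a
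cylinder over a transverse link. One is to follow the Liouville flow,
which is possible as long as the link avoids the stable manifolds of
the critical points. The other is to follow an isotopy $L_u(\phi)$,
$u\in[0,1]$, of transverse links in a level with contact form
$\beta$, constant for $u$ near $0$ and $1$. Indeed, the embedding
$(q,\phi)\mapsto(q,L_{q/R}(\phi))$ pulls $d(e^q\beta)$ back to
\[
e^q\big(\beta(\del_\phi L)+O(1/R)\big)\,dq\wedge d\phi,
\]
so the trace of the isotopy is symplectic after enough stretching.

We will also use the braiding theorem of Mitsumatsu--Mori and
Pavelescu \cite{Pa}: given an open book supporting a contact
structure, every transverse link is transversely isotopic to a
\emph{braid}, that is, to a link disjoint from the binding and
positively transverse to the pages.

\begin{lem}\label{lem:annulus}
After stretching, $V$ contains a properly embedded symplectic annulus
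$\hat A$ with $\hat A\cap U=A$, which near $Y$ is the cylinder over a
transverse link $L$. The link $L$ is null-homologous in $Y$, and is a
braid for the open book of Example~\ref{ex:bundle}.
\end{lem}

\begin{proof}
Let $Y_1$ be a level separating the critical points of index $1$ from
those of index $2$. The stable manifolds of the former meet $\del U$
in finitely many points. The stable discs of the latter meet $Y_1$ in
a Legendrian link $\bigcup K_j$. Their unstable discs $\Delta_j$
reach $Y$ and generate $H_2(V,Y;\Z)$.

Move $\del A$ off the finite set by a small transverse isotopy, and
flow up to a link $L_1\subset Y_1$. Move $L_1$ off $\bigcup K_j$ by
another small isotopy, and flow up to $Y$. This extends $A$ to a
properly embedded symplectic annulus. We claim that its class in
$H_2(V,Y;\Z)$ can be changed by $\pm[\Delta_j]$, for any $j$ and
either sign.

Choose an embedded Legendrian arc in $Y_1$ which starts on $L_1$,
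crosses $K_j$ once, transversally within the contact plane, and is
otherwise disjoint from $L_1\cup\bigcup K_i$. Thicken it to a narrow
strip transverse to the contact planes, with one short edge on $L_1$.
The characteristic foliation of the strip is nonsingular and has the
arc as a leaf. So the strip has coordinates
$(u,w)\in[0,1]\times(-\delta,\delta)$ in which $L_1=\{u=0\}$ and the
lines $w=\mathrm{const}$ are Legendrian. Every graph $u=f(w)$ is
then a transverse arc. Letting a bump function $f$ grow, we obtain a
transverse isotopy of $L_1$ which crosses $K_j$ exactly once. The
sign of the crossing is determined by the direction in which the
Legendrian arc crosses $K_j$, which we are free to choose.

Insert the trace of this isotopy before flowing up to $Y$. Apart from
a small meridian disc of $K_j$, the region swept out by the isotopy
is carried into $Y$ by the Liouville flow. The meridian disc,
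together with the flow of its boundary, represents $\pm[\Delta_j]$.
This proves the claim.

After finitely many such moves, the annulus represents zero in
$H_2(V,Y;\Z)$, and so its boundary is null-homologous in $Y$. A final
transverse isotopy in $Y$ makes the boundary a braid.
\end{proof}

\begin{proposition}\label{prop:surface}
Let $M$ be a closed 4-manifold with $b^+>0$ and $b^+-b_1$ odd. Then
some blow-up $M_2$ of $M$ contains $U$, and has a symplectic form
branched along $T$ which equals $d\lambda$ on $U$, together with a
closed connected symplectic surface $\Sigma$ such that
\begin{enumerate}
\item $\Sigma\cap U=A$;
\item $\Sigma\setminus A$ is connected, and
$H_1(\Sigma\setminus A,\Z)\to H_1(M_2,\Z)$ is surjective;
\item $g(\Sigma)\geq2$ and $\Sigma\cdot\Sigma>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V$, $\hat A$ and $L$ from Lemma~\ref{lem:annulus}. Adding a
piece of symplectization, we may assume that the contact form on
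$\del V$ is a constant multiple of $\alpha$. Glue on $(N,\omega_N)$
to obtain $M_1$. The annulus $\hat A$ continues into $N\setminus F$
as the cylinder $Z=[0,\infty)\times L$, on which
$\omega_N=f'dq\wedge\alpha$ is positive.

Let $\tilde N$ be the complex blow-up of $N$ at the points
$p_1,\dots,p_d$ of the zero section, and let $M_2=V\cup\tilde N$. As
$L$ avoids the binding, the closure of $Z$ avoids the points $p_i$.
So $\tilde N$ has a K\"ahler form $\tilde\omega$ which agrees with
$\omega_N$ near $Y$ and near $Z$.

The map $F\times\C\to\Lambda$, $(z,t)\mapsto t\,s(z)$, lifts to a
holomorphic open embedding in the blow-up of $\Lambda$. For small
$\delta$ it identifies $F\times D_{2\delta}$, where
$D_{2\delta}=\{|t|\leq2\delta\}$, with a neighbourhood of the proper
transform $\tilde F$ of $F$ in the interior of $\tilde N$. Along the
rays of $Z$, the modulus $|t|$ decreases and $\arg t$ is constant.
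Along $L$, the function $\arg t$ strictly decreases, because $L$ is a
braid. Hence $t$ restricts to an orientation-preserving covering map
\[
Z\cap(F\times D_{2\delta})\longrightarrow D_{2\delta}\setminus\{0\}.
\]
Its degree $n$ is at least $2$, since $L$ has two components. The
link $Z\cap\{|t|=\delta\}$ has the same projection to $F$ as $L$, and
so it is null-homologous in $F\times D_\delta$.

By Lemma~\ref{lem:braids} of the Appendix, we can replace the part of
$Z$ over $D_\delta$ by a compact embedded oriented surface
$S\subset F\times D_\delta$ which agrees with $Z$ near its boundary.
The map $t|_S$ is an orientation-preserving local diffeomorphism
except at finitely many points, where the oriented tangent plane of
$S$ is that of the fibre $F\times\{t\}$. Let
\[
\Sigma=\hat A\ \cup\ \big(Z\cap\{|t|\geq\delta\}\big)\ \cup\ S .
\]

We make $\Sigma$ symplectic by Thurston's device \cite{Th}. Let
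$\sigma_0\geq0$ be a 2-form supported in the interior of
$D_{2\delta}$ and positive on $D_\delta$. For every $R\geq0$, the
form $\tilde\omega+R\,t^*\sigma_0$ is K\"ahler on $\tilde N$, equals
$\omega_N$ near $Y$, and is positive on $Z$. On $S$, the form
$t^*\sigma_0$ is positive away from the finitely many exceptional
points, and at those points $\tilde\omega$ is positive. Since $S$ is
compact, $\Sigma$ is symplectic for large $R$.

Property 1 holds by construction. For the others, we use the second
part of Lemma~\ref{lem:braids}, with an integer $m\geq2$, before
choosing $R$. Then $S$ is connected, has genus at least
$m\,g(F)\geq2$, and $H_1(S,\Z)$ surjects onto $H_1(F,\Z)$ and hence
onto $H_1(M_2,\Z)$. The surface $\Sigma\setminus A$ is $S$ with
collars added, so property 2 follows. Finally,
$[\Sigma]=[\Sigma_0]+m[\tilde F]$, where $\Sigma_0$ does not depend
on $m$. As $\tilde F\cdot\tilde F=0$ and $\tilde F\cdot\Sigma_0=n$,
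we have $\Sigma\cdot\Sigma=\Sigma_0\cdot\Sigma_0+2mn$, which is
positive for large $m$.
\end{proof}

A small symplectic blow-up at a point of $\Sigma\setminus A$ lowers
$\Sigma\cdot\Sigma$ by one, once $\Sigma$ is replaced by its proper
transform. It preserves the genus of $\Sigma$ and properties 1 and 2.
These two properties give the homological condition in
Theorem~\ref{thm:surgery}.

\begin{lem}\label{lem:essential}
Let $M'$ be a closed 4-manifold containing $U$, and let
$\Sigma\subset M'$ be a closed oriented surface with properties 1 and
2 of Proposition~\ref{prop:surface}. Then
$[T]\neq0\in H_2(M'\setminus\Sigma,\R)$.
\end{lem}

\begin{proof}
The torus $T$ bounds the solid torus
$Q=\{x=0,\ y\leq1\}\subset U$, which meets $\Sigma$ transversally
along the core circle of $A$. Close up the arc $A\cap\{\theta_1=0\}$
by a path in $\Sigma\setminus A$. By property 2, we can add a cycle
in $\Sigma\setminus A$ to obtain a 1-cycle $\ell$ on $\Sigma$ which
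is null-homologous in $M'$. We have $\ell\cdot Q=\pm1$. If $T$
bounded a real 3-chain $Q'$ in $M'\setminus\Sigma$, then the 3-cycle
$Q-Q'$ would have intersection number $\pm1$ with $\ell$, which is
impossible.
\end{proof}


\section{Existence and examples}\label{sec:examples}

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected oriented 4-manifold with $b^+(M)>0$.
The following are equivalent.
\begin{itemize}
\item[i)] $b^+(M)-b_1(M)$ is odd.
\item[ii)] Some blow-up of $M$ is almost complex.
\item[iii)] There is an integer $k_0$ such that, for every $k\geq k_0$
and every closed 3-form $H$ on $M\#k\cpbar$, the pair
$(M\#k\cpbar,H)$ admits a generalized complex structure.
\end{itemize}
The structures in iii) can be chosen to have type change of order two
along a connected surface of genus at least two.
\end{theorem}

\begin{proof}
Generalized complex manifolds are almost complex \cite{Gu}, so iii)
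implies ii). On a closed almost complex 4-manifold,
$2e+3\sign=c_1^2\equiv\sign$ mod $8$. By \eqref{eq:parity}, this says
that $b^+-b_1$ is odd. Blowing up changes neither $b^+$ nor $b_1$, so
ii) implies i).

Assume i), and take $M_2$ and $\Sigma$ from
Proposition~\ref{prop:surface}. Blow up symplectically at
$\Sigma\cdot\Sigma+2g(\Sigma)-2$ points of $\Sigma\setminus A$, so
that the proper transform has self-intersection $2-2g(\Sigma)$. Call
the resulting manifold $M\#k_0\cpbar$. For $k>k_0$, blow up $k-k_0$
further points away from $\Sigma\cup U$. By property 2 and
Lemma~\ref{lem:essential}, all the hypotheses of
Theorem~\ref{thm:surgery} hold, including the surjectivity on $H_1$.
This gives iii) and the last assertion.
\end{proof}

\begin{ex}[Simply connected manifolds]
A closed simply connected almost complex 4-manifold has $b^+$ odd,
and so it always has a generalized complex blow-up. This applies to
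any connected sum of three simply connected manifolds with $b^+$ odd.
It also applies to every exotic smooth structure on a simply
connected complex surface, such as the homotopy $K3$ surfaces which
Fintushel and Stern \cite{FS} associate to knots with non-monic
Alexander polynomial. For the connected sums and for these homotopy
$K3$ surfaces, the Seiberg--Witten invariants of every blow-up are
incompatible with a symplectic structure \cite{Ta94,FS}. Since simply
connected compact complex surfaces are K\"ahler, no blow-up is
complex either.
\end{ex}

\begin{ex}[Connected summands]
Let $M$ be any closed connected oriented 4-manifold. Exactly one of
$M\#\C P^2$ and $M\#2\C P^2$ satisfies i), and both have $b^+>0$.
Hence one of
\[
M\#\C P^2\#k\cpbar,\qquad M\#2\C P^2\#k\cpbar
\]
is generalized complex for all large $k$. In particular, $M$ is a
connected summand of a generalized complex manifold, which may be
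taken with $H=0$ and has the same fundamental group as $M$.
\end{ex}

The construction also has a purely symplectic consequence.

\begin{ex}[Symplectic doubles]
Let $M$ have $b^+>0$ and $b^+-b_1$ odd. Blow up $M_2$ at points of
$\Sigma\setminus A$ until $\Sigma\cdot\Sigma=0$, and call the result
$M'$. We claim that the fibre sum $M'\#_\Sigma M'$ is symplectic,
although $M'$ need not be.

The end of $M'\setminus\Sigma$ is $(0,u_0)\times S^1\times\Sigma$,
with $\omega=\sigma+du\wedge d\theta$, and we join two copies along
$u=0$ using $(u,\theta)\mapsto(-u,-\theta)$. By
Lemma~\ref{lem:essential}, there is a closed 2-form $\eta$ on
$M'\setminus\Sigma$ with $\int_T\eta=\int_T\kappa$. Since
$\int_T\omega=0$, we can subtract a multiple of $\omega$ so that
$\eta$ also integrates to zero over a parallel copy of $\Sigma$.
After subtracting an exact form, $\eta$ equals $\kappa$ near $T$ and
$d\theta\wedge a$ on the end, for a closed 1-form $a$ on $\Sigma$. So
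the forms $\omega+\eps\eta$ on the first copy and $\omega-\eps\eta$
on the second glue together. As in Lemma~\ref{lem:perturb}, the
result is symplectic for small $\eps\neq0$.
\end{ex}

\begin{remark}
The proof gives no explicit bound for $k_0$, because the handle
attachments provided by (b), and hence the braid $L$, are not
controlled. The hypothesis $b^+>0$ is needed for the disc bundle $N$,
and we make no claim when $b^+=0$. We do not know whether the
structures in Theorem~\ref{thm:main} can always be replaced by stable
ones.
\end{remark}


\appendix
\section*{Appendix -- Surface braids}
\setcounter{section}{1}
\setcounter{theorem}{0}

Let $F$ be a closed connected Riemann surface and $D\subset\C$ a
closed disc. A \emph{positive multisection} of degree $n$ is a
properly embedded oriented surface $S\subset F\times D$ with the
following properties. Its projection to $D$ is an
orientation-preserving branched covering of degree $n$, which is a
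local diffeomorphism except at finitely many interior points. At each
of these points, the oriented tangent plane of $S$ is that of the
fibre. These surfaces are analogues of Rudolph's quasipositive
braided surfaces \cite{Ru}. Because $F$ is closed, the only condition
on their boundaries is homological.

\begin{lem}\label{lem:braids}
Let $n\geq2$. An unbranched multisection of degree $n$ over a collar
of $\del D$, whose boundary over $\del D$ is null-homologous in
$F\times D$, agrees near $\del D$ with a positive multisection $S_0$.

Moreover, for every $m\geq1$ there is a connected positive
multisection $S$, equal to $S_0$ near $\del D$, such that
$[S-S_0]=m[F]$, the genus of $S$ is at least $m\,g(F)$, and
$H_1(S,\Z)\to H_1(F,\Z)$ is surjective.
\end{lem}

\begin{proof}
The symmetric product $\Sym^nF$ is a complex manifold with
fundamental group $H_1(F,\Z)$. The divisors with a repeated point
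form an irreducible hypersurface $\Delta$, and
$B_n(F)=\pi_1(\Sym^nF\setminus\Delta)$ is the braid group of $F$. By
general position, the kernel of $B_n(F)\to H_1(F,\Z)$ is generated by
the positive meridians of $\Delta$. These are all conjugate, since
$\Delta$ is irreducible.

Call a smooth map from a Riemann surface to $\Sym^nF$
\emph{positive} if it meets $\Delta$ only at divisors with $n-1$
distinct points, and is holomorphic and transverse to $\Delta$ near
each intersection. A positive map $f$ on $D$, with $f(\del D)$
disjoint from $\Delta$, defines the positive multisection
$\{(z,t):z\in f(t)\}$. Indeed, near a repeated point this set is the
complex curve $z^2+a(t)z+b(t)=0$, where $a^2-4b$ has a simple zero,
and this curve is smooth and tangent to the fibre.

Since $n\geq2$, there is an orientation-preserving simple branched
covering $\varphi\colon F\to S^2$ of degree $n$. Composing it with a
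diffeomorphism of $F$, we may assume that it is holomorphic near its
ramification points. Then $f_\varphi(t)=\varphi^{-1}(t)$ is a
positive map $S^2\to\Sym^nF$ which meets $\Delta$ in
$2g(F)-2+2n>0$ points. So a nonempty product of positive meridians is
trivial in $B_n(F)$. It follows that the inverse of one positive
meridian is a product of positive meridians, and by conjugation the
same is true for all of them. Therefore every element of the kernel
of $B_n(F)\to H_1(F,\Z)$ is a product of positive meridians.

The given multisection defines a loop in $\Sym^nF\setminus\Delta$
whose class lies in this kernel. Writing it as a product of positive
meridians, and filling each meridian with a small holomorphic disc,
we extend it to a positive map $f$ on $D$. This defines $S_0$.

Since $\Sym^nF\setminus\Delta$ is connected, we can deform $f$ and
$f_\varphi$, away from $\Delta$ and $\del D$, to be constant with the
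same value on small discs. Their connected sum is then a positive map
on $D$. Its multisection is obtained from $S_0$ by removing $n$
horizontal discs and inserting a copy of the graph of $\varphi$ with
$n$ discs removed. This graph projects to $F$ with degree one, so the
homology class changes by $[F]$. The inserted surface is connected,
has genus $g(F)$, and its first homology surjects onto that of $F$.
It is the entire preimage of a disc in $D$, and every component of a
multisection surjects onto $D$, so the new multisection is connected.
Performing this operation over $m$ disjoint discs gives $S$.
\end{proof}


\begin{thebibliography}{99}

\bibitem{CG07} G.~R. Cavalcanti and M. Gualtieri, \emph{A surgery for
generalized complex structures on 4-manifolds}, J. Differential Geom.
76 (2007), 35--43.

\bibitem{CG09} G.~R. Cavalcanti and M. Gualtieri, \emph{Blow-up of
generalized complex 4-manifolds}, J. Topol. 2 (2009), 840--864.

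\bibitem{CKW} G.~R. Cavalcanti, R.~L. Klaasse and A. Witte,
\emph{Self-crossing stable generalized complex structures},
arXiv:2004.07559.

\bibitem{CW} G.~R. Cavalcanti and B. Wensink, \emph{Symplectizing
stable generalized complex four-manifolds}, arXiv:2611.29572.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to
Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012. See
also Theorem 5.1 of their survey \emph{Flexible Weinstein manifolds},
arXiv:1305.1635.

\bibitem{DG} F. Ding and H. Geiges, \emph{Symplectic fillability of
tight contact structures on torus bundles}, Algebr. Geom. Topol. 1
(2001), 153--172.

\bibitem{El} Y. Eliashberg, \emph{Classification of overtwisted
contact structures on 3-manifolds}, Invent. Math. 98 (1989),
623--637.

\bibitem{EM} Y. Eliashberg and E. Murphy, \emph{Making cobordisms
symplectic}, J. Amer. Math. Soc. 36 (2023), 1--29; arXiv:1504.06312.

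\bibitem{EG} J.~B. Etnyre and M. Golla, \emph{Symplectic hats},
J. Topol. 15 (2022), 2216--2269.

\bibitem{FS} R. Fintushel and R.~J. Stern, \emph{Knots, links, and
4-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem{GK} D.~T. Gay and R. Kirby, \emph{Constructing symplectic
forms on 4-manifolds which vanish on circles}, Geom. Topol. 8 (2004),
743--777.

\bibitem{Gi} E. Giroux, \emph{Une structure de contact, m\^eme
tendue, est plus ou moins tordue}, Ann. Sci. \'Ec. Norm. Sup\'er. 27
(1994), 697--705.

\bibitem{Go} R.~E. Gompf, \emph{A new construction of symplectic
manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem{GS} R.~E. Gompf and A.~I. Stipsicz, \emph{4-manifolds and
Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{GH} R. Goto and K. Hayano, \emph{$C^\infty$-logarithmic
transformations and generalized complex structures}, J. Symplectic
Geom. 14 (2016), 341--357.

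\bibitem{Gu} M. Gualtieri, \emph{Generalized complex geometry}, Ann.
of Math. 174 (2011), 75--123.

\bibitem{Hi} N. Hitchin, \emph{Generalized Calabi--Yau manifolds},
Q. J. Math. 54 (2003), 281--308.

\bibitem{Mc} D. McDuff, \emph{Symplectic manifolds with contact type
boundaries}, Invent. Math. 103 (1991), 651--671.

\bibitem{NW} K. Niederkr\"uger and C. Wendl, \emph{Weak symplectic
fillings and holomorphic curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 44
(2011), 801--853.

\bibitem{Pa} E. Pavelescu, \emph{Braiding knots in contact
3-manifolds}, Pacific J. Math. 253 (2011), 475--487.

\bibitem{Ru} L. Rudolph, \emph{Algebraic functions and closed
braids}, Topology 22 (1983), 191--202.

\bibitem{Ta92} C.~H. Taubes, \emph{The existence of anti-self-dual
conformal structures}, J. Differential Geom. 36 (1992), 163--253.

\bibitem{Ta94} C.~H. Taubes, \emph{The Seiberg--Witten invariants and
symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

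\bibitem{Th} W.~P. Thurston, \emph{Some simple examples of symplectic
manifolds}, Proc. Amer. Math. Soc. 55 (1976), 467--468.

\bibitem{To} R. Torres, \emph{Constructions of generalized complex
structures in dimension four}, Comm. Math. Phys. 314 (2012),
351--371.

\end{thebibliography}

\end{document}
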